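\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[Nuclear dimension for foliations]{The nuclear dimension of $C^*$-algebras associated to foliations of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
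\newcommand{\dimnucone}{\dim_{\mathrm{nuc}}^{+1}}

\begin{document}

\begin{abstract}
We consider transversely $C^1$ foliations with leaves of any dimension. If the holonomy groups are virtually abelian of bounded rank, we show that the foliation $C^*$-algebra has finite nuclear dimension if and only if the foliation is amenable. If the holonomy groupoid has polynomial growth, we show that the nuclear dimension is always finite. The foliation need not be minimal or come from a group action, and its holonomy groupoid need not be Hausdorff. The main new technique is an induction on what we call the depth of an \'etale groupoid, which reduces bounds on nuclear dimension to the case of continuously varying isotropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ} extends covering dimension to $C^*$-algebras, and its finiteness is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras (see \cite{TWW}). Foliations are a basic geometric source of $C^*$-algebras \cite{Con}, so one would like to know which foliation algebras have finite nuclear dimension. Amenability of the holonomy groupoid is necessary. It is not sufficient, even for analytic foliations of closed $3$-manifolds, because a single holonomy group can be too large (Example~\ref{eg:wreath}).

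Hirshberg and Wu \cite{HW21} proved finiteness for orientable line foliations, by presenting the algebra as a quotient of the crossed product by a flow. Later results are of two kinds. The first kind uses a group action, such as a free action of a Lie group of polynomial growth \cite{EFR} or an arbitrary action of a finitely generated virtually nilpotent group \cite{HW23}. The second kind concerns Hausdorff \'etale groupoids whose isotropy is trivial or varies continuously, under a hypothesis of finite dynamic asymptotic dimension \cite{GWY,CDGHV,BL,aHW}. Austad and B\"onicke \cite{AuB} recently verified that hypothesis for principal ample groupoids of polynomial growth. For minimal systems there are also recent comparison theorems which need only amenability \cite{GL,ET}.

These results leave out most foliations with holonomy. In general there is no acting group, and the holonomy groupoid is often non-Hausdorff. Moreover, its isotropy is discontinuous wherever it is nontrivial, since a nontrivial holonomy germ moves nearby leaves.

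The purpose of this paper is to treat such foliations. Let $(M,\mathfrak F)$ be a transversely $C^1$ foliation of codimension $q$, with leaves of any dimension. We show in Theorem~\ref{thm:foliation} that if its holonomy groups are virtually abelian of rank at most $h$, then
\[
\dimnuc C^*_r(M,\mathfrak F)<\infty \quad\Longleftrightarrow\quad \mathfrak F \text{ is amenable.}
\]
The bound depends only on $q$ and $h$. For abelian holonomy it is
\[
\dimnuc C^*_r(M,\mathfrak F)\le 2^{q+h}(q+h+3)-1 .
\]
We also show that if the holonomy groupoid has polynomial growth of degree at most $p$, then the nuclear dimension is bounded in terms of $p$ and $q$, with no further assumption on the holonomy groups. Both statements follow from Theorem~\ref{thm:main}, which concerns \'etale groupoids. That theorem also applies to every amenable $C^1$ action of a CAT(0) group on a manifold (Corollary~\ref{cor:cat0}).

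We now outline the proof. A \emph{flag} at a point $x$ is a sequence of loops at $x$ whose common fixed sets form a strictly decreasing chain of germs. The \emph{depth} of a groupoid is the supremum of the lengths of its flags, so depth zero means that the isotropy is open. Suppose the depth is $k$. The points which carry a flag of length $k$ made of short loops form a compact set. This set is not invariant. However, we show that it lies in a closed set which is invariant under a large open subgroupoid, and on which the depth is at most $k-1$. Away from this set there are no short flags of length $k$. Letting ``short'' tend to infinity, we obtain a second groupoid of depth at most $k-1$, whose algebra maps into the sequence algebra. Thus each unit of depth at most doubles the number of colors needed (Theorem~\ref{thm:reduction}). This argument develops the separation of short and long orbits in \cite{HW17,HW21} and the nearsighted stabilizers of \cite{HW23}. Differentiability is used to bound the depth (Lemma~\ref{lem:smooth}).

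In depth zero we dualize the isotropy and arrive at a principal groupoid. Since we assume only amenability, we have no covers by towers of bounded multiplicity. Instead we find one set with bounded components which is so large that its complement can be copied many times into it. The copies carry approximately central isometries, and so the complement is handled by the theorem of \cite{BGSW} on $\mathcal O_\infty$-stable algebras. The combinatorics here is closely related to the comparison theorems of \cite{GL,ET,LMW} and to the matching theory of \cite{BKS,BBW}. We need it without minimality and in positive dimension, so we give complete proofs.

Two limitations should be noted. The theorem of \cite{HW21} needs no differentiability, and we do not recover it for foliations which are merely continuous. Also, for amenable foliations with general polycyclic holonomy we only obtain the reduction to open isotropy; we do not know how to finish that case.

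\section{Preliminaries}

We write $\dimnucone A=\dimnuc A+1$ and $A_\infty=\ell^\infty(A)/c_0(A)$. For the classical dimension theory used below we refer to \cite{Eng}. The following results are used throughout.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item \cite{WZ} Nuclear dimension does not increase on passing to ideals, quotients and direct limits. It is Morita invariant, and $\dimnucone$ is subadditive in extensions. A separable subalgebra of $A$ is contained in a separable subalgebra of nuclear dimension at most $\dimnuc A$.
\item \cite[Lemma 3.3]{HW17} A separable $C_0(X)$-algebra satisfies $\dimnucone A\le(\dim X+1)\sup_x\dimnucone A_x$.
\item \cite{Win,WZ} The nuclear dimension of a separable subhomogeneous algebra is the maximum over $j$ of the dimension of its space of $j$-dimensional irreducible representations.
\item \cite{BGSW} If $A$ is separable and nuclear, then $\dimnuc(A\otimes\mathcal O_\infty)\le1$.
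\item \cite[Theorem A]{EW} There is a function $\nu$ such that $\dimnucone C^*(H)\le\nu(h)$ for all virtually polycyclic groups $H$ of Hirsch length at most $h$.
\end{enumerate}
\end{thm}

Let $\cF\subset A$ be finite and let $\eps>0$. A map $\eta\colon A\to A$ is \emph{$c$-approximable on $(\cF,\eps)$} if there are a finite dimensional algebra $F=F_1\oplus\dots\oplus F_c$, a completely positive contraction $\psi\colon A\to F$, and a map $\varphi\colon F\to A$ which is an order zero contraction on each $F_i$, such that $\|\varphi\psi(a)-\eta(a)\|<\eps$ for $a\in\cF$. The numbers $c$ add when maps are added. For a positive contraction $f\in M(A)$ we put $\kappa_f(a)=f^{1/2}af^{1/2}$.

\begin{lem}\label{lem:approx}
Fix $\cF$ and $\eps$.
\begin{enumerate}
\item If $\kappa_f(\cF)\subset B\subset A$ and $\dimnucone B\le c$, then $\kappa_f$ is $c$-approximable.
\item Suppose $f=(f_n)$ commutes with $A$ in $M(A)_\infty$, $fA\subset B\subset A_\infty$ and $\dimnucone B\le c$. Then $\kappa_{f_n}$ is $c$-approximable for all large $n$.
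\item Suppose $\kappa_f(\cF)\subset B\subset A$, and $I\lhd B$ satisfies $\dimnucone(B/I)\le c$. Let $(u_\lambda)$ be an approximate unit of $I$ which is quasicentral in $B$ and commutes with $f$. Then $\kappa_{f(1-u_\lambda)}$ is $c$-approximable for all large $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), extend the downward map of an approximation for $B$ by Arveson's theorem, and precompose with $\kappa_f$. For (2), precompose an approximation for $B$ with $a\mapsto fa$, and lift its order zero maps to sequences of order zero maps. For (3), lift the order zero maps of an approximation for $B/I$, compress them by $(1-u_\lambda)^{1/2}$ and perturb them to order zero maps, as in \cite[Proposition 2.9]{WZ}. Then extend the downward map as in (1).
\end{proof}

Our \'etale groupoids $G$ are second countable and have locally compact Hausdorff unit space $X$, but they need not be Hausdorff. By a \emph{compact} subset of $G$ we mean a finite union of compact subsets of open bisections. An open bisection $U$ defines a homeomorphism $\theta_U\colon s(U)\to r(U)$. For $K\subset G$ and $Z\subset X$ we write $KZ=r(K\cap s^{-1}(Z))$. We call $K$ \emph{symmetric} if $K=K^{-1}\supset s(K)$. For a function $f$ on $X$ we put
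\[
\var_K(f)=\sup_{g\in K}|f(r(g))-f(s(g))| .
\]
If $a\in C_c(U)$ is supported in $K$, then $\|[f,a]\|\le\var_K(f)\|a\|$.

The full algebra $C^*(G)$ is the crossed product of $C_0(X)$ by the inverse semigroup of open bisections \cite{Exe}. Hence an open subgroupoid $G_0$ gives a homomorphism $C^*(G_0)\to C^*(G)$. Also, if $F$ is closed and invariant, then the quotient of $C^*(G)$ by the ideal generated by $C_0(X\setminus F)$ is $C^*(G|_F)$.

Amenability of $G$ is equivalent to the existence of Borel approximately invariant means \cite{Ren,BGHL}, and to nuclearity of $C^*_r(G)$ \cite[Theorem A]{BuMa}. The first description shows that it passes to open subgroupoids, to closed invariant restrictions, to transformation groupoids $G\ltimes Y$, and to the quotient by the isotropy when that is open. We say that $G$ has \emph{polynomial growth of degree at most $p\in\N$} if for each compact $K$ there is $C$ with $|K^n\cap s^{-1}(x)|\le Cn^p$ for all $x$ and all $n\ge1$. This property has the same permanence properties.

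\begin{lem}\label{lem:cutoff}
Let $K\subset G$ be compact and symmetric, let $Z\subset X$ be compact, and let $O$ be an open set containing $Z\cup K^mZ$. Then there is $\beta\in C_c(O)$ with $0\le\beta\le1$, $\beta=1$ near $Z$, and $\var_K(\beta)\le1/m$.
\end{lem}

\begin{proof}
Put $O_m=O$ and $O_j=\{x\in O_{j+1}\mid Kx\subset O_{j+1}\}$. These sets are open, and $Z\subset O_0$. Choose $\beta_j\in C_c(O_j)$ with values in $[0,1]$ such that $\beta_0=1$ near $Z$ and $\beta_{j+1}=1$ on $\supp\beta_j\cup K\supp\beta_j$. Take $\beta=(\beta_0+\dots+\beta_{m-1})/m$.
\end{proof}

\section{Fractional matchings in principal groupoids}\label{sec:match}

In this section and the next, $R$ is a principal \'etale groupoid with unit space $Y$, and $\dim Y\le d$. Such a groupoid is Hausdorff. We regard it as an equivalence relation, in which $(y,x)$ is the arrow from $x$ to $y$. We first introduce a substitute for compact open sets, using a general position argument in the spirit of \cite{Sza}.

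\begin{lem}\label{lem:generic}
There are countable bases $\cU_0,\dots,\cU_d$ of $Y$, consisting of relatively compact open sets, such that for each orbit there are at most $d$ triples $(l,U,y)$ with $U\in\cU_l$ and with $y\in\partial U$ in that orbit.
\end{lem}

\begin{proof}
Consider the Polish space of sequences $(f_n)$ in $C_0(Y,\R)$. Let $C\subset Y$ be compact. Let $\theta_0,\dots,\theta_d$ be defined near $C$ by bisections, and let $n_0,\dots,n_d$ be such that the sets $\{n_i\}\times\theta_i(C)$ are disjoint. Since $\dim C\le d$, any map $C\to\R^{d+1}$ can be approximated by maps which omit a given point. By Tietze's theorem, the sequences for which $(f_{n_i}\circ\theta_i)_i$ omits $(\frac12,\dots,\frac12)$ on $C$ therefore form a dense open set. Countably many such configurations account for all $(d+1)$-tuples of distinct pairs $(n_i,y_i)$ with the $y_i$ in one orbit. By Baire's theorem, some sequence lies in all the corresponding open sets and is dense in $C_0(Y,\R)$ along each residue class modulo $d+1$. Let $\cU_l$ consist of the sets $\{f_n>\frac12\}$ with $n\equiv l$.
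\end{proof}

\begin{defn}
Fix $l$. A compact set $Z\subset Y$ is \emph{thin} if $Z\subset K(\partial U_1\cup\dots\cup\partial U_n)$ for some compact $K\subset R$ and some $U_i\in\cU_l$. A relatively compact set $S\subset R$ is \emph{tame} if $s(\partial S)$ is thin. A function is \emph{tame} if it takes finitely many values and its nonzero level sets are tame. A partially defined map of $Y$ is \emph{tame} if its graph is a tame subset of $R$.
\end{defn}

Thin sets are closed under finite unions and under translation by compact sets, and a thin set meets the orbits in boundedly many points. Tame open bisections form a basis of $R$.

\begin{rmk}\label{rmk:local}
Suppose we are given finitely many tame sets, including a symmetric one $K$. For each $L$, the finite structure which they induce on the ball $K^Lx$ is locally constant in $x$ outside a thin set. Hence any subset of $K^L$ which is determined by a rule depending only on this structure is tame. In particular, Boolean combinations, products and inverses of tame sets are tame.

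If $K$ is compact, then $K\setminus Y$ is compact and contains no loops. So any tame set $E\subset Y$ has a finite tame coloring in which distinct $K$-related points have different colors. All constructions in this section consist of finitely many local rules: we go through the colors of such a coloring, treat all points of one color simultaneously, and use the colors to break ties. Their results are therefore tame.
\end{rmk}

Let $K$ be symmetric and relatively compact. We call $\Gamma\subset Y$ \emph{$K$-bounded} if the components of the graph which $K$ induces on $\Gamma$ have bounded cardinality.

\begin{lem}\label{lem:union}
\begin{enumerate}
\item If the $K$-components of $\Gamma$ have at most $c$ points and $\Gamma'$ is $K^{c+1}$-bounded, then $\Gamma\cup\Gamma'$ is $K$-bounded.
\item Every thin set has a $K$-bounded open neighborhood.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On a simple path in $\Gamma\cup\Gamma'$, consecutive visits to $\Gamma'$ are $K^{c+1}$-related. So a component of the union either lies in $\Gamma$, or lies within $c$ steps of a single $K^{c+1}$-component of $\Gamma'$. The degrees of the graph are bounded.

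(2) Suppose $Z$ meets each orbit in at most $c$ points, and that all its neighborhoods contain $K$-connected sets of size $c+1$. Since $\overline K^{c}\setminus Y$ is compact, a subsequence of such sets converges to $c+1$ distinct points of $Z$ in one orbit. This is a contradiction.
\end{proof}

For the rest of this section, $R$ is amenable.

\begin{lem}\label{lem:xi}
Let $E\subset Y$ and $K\subset R|_E$ be tame, and let $\eta>0$. There is a tame function $\xi\ge0$ on $R|_E$ such that $\xi_y=\xi(y,\cdot)$ is a probability vector for $y\in E$, and $\|\xi_y-\xi_{y'}\|_1<\eta$ for $(y,y')\in K$.
\end{lem}

\begin{proof}
Amenability provides a function in $C_c(R)_+$ which has these properties up to a small error, except that its rows need not be supported in $E$ \cite{ADR}. Approximate it by a tame function, and normalize the rows indexed by $E$. For each $z$ occurring in such a row, let $z'$ be the first point of $E$ whose row contains $z$. Push the rows forward along $z\mapsto z'$.
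\end{proof}

The next lemma rounds fractional matchings. It combines the standard cancellation of cycles (compare \cite{BKS,BBW}) with an averaging of orientations.

\begin{lem}\label{lem:round}
Let $E_-,E_+\subset Y$ be disjoint tame sets. Let $\omega\ge0$ be a tame function on $R\cap(E_-\times E_+)$ with $\sum_y\omega(x,y)\ge Q$ for $x\in E_-$ and $\sum_x\omega(x,y)\le1$ for $y\in E_+$. Then there is a tame set of pairs $(x,y)$ with $\omega(x,y)>0$, in which each $x\in E_-$ occurs at least $Q-2$ times and each $y\in E_+$ at most once.
\end{lem}

\begin{proof}
Regard the pairs with $\omega>0$ as the edges of a bipartite graph. Choose $\xi$ on $E_-\cup E_+$ with $\|\xi_x-\xi_y\|_1<1/3$ along edges, and put $F_z=\{y\mid\xi(y,z)>0\}$. Color the points $z$ so that the sets $F_z$ of one color are disjoint, and go through the colors. As long as the graph induced on $F_z$ contains a cycle, alternately add and subtract a constant along that cycle until some edge gets weight zero. This preserves row and column sums and creates no edges. At the end, each $F_z$ induces a forest, and we orient each of these forests with out-degrees at most one.

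For a remaining edge $\{x,y\}$, let $\pi(x,y)$ be the sum of $\min(\xi(x,z),\xi(y,z))$ over those $z$ whose forest contains the edge and orients it from $x$ to $y$. Then $\sum_y\pi(x,y)\le1$ at every vertex $x$, and $\pi(x,y)+\pi(y,x)>5/6$ on every edge. Select $(x,y)\in E_-\times E_+$ if $\pi(y,x)>1/2$. Each $y$ is selected at most once. An unselected edge has $\pi(x,y)>1/3$, so there are at most two of these at $x$. Finally, $x$ has at least $Q$ edges, because all weights are at most one.
\end{proof}

For nonnegative tame functions on a tame set $E$, write $f\preccurlyeq g$ if there is a tame $\omega\ge0$ on $R|_E$ with $\sum_y\omega(x,y)=f(x)$ and $\sum_x\omega(x,y)\le g(y)$. This preorder extends the pointwise order, and is compatible with sums and positive scalars. A \emph{mean} is an additive $\preccurlyeq$-monotone map $\mu$ from these functions to $[0,\infty)$. We write $\mu(W)$ for $\mu(1_W)$.

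\begin{lem}\label{lem:large}
Let $E$ be tame, let $K\subset R|_E$ be symmetric and tame with $E\subset K$, and let $Q\ge1$. There is a $K$-bounded tame set $\Gamma\subset E$ with $Q\,1_{E\setminus\Gamma}\preccurlyeq1_\Gamma$.
\end{lem}

\begin{proof}
Fix $\delta>0$ with $2\delta<1/(Q+1)$. Choose $\xi$ on $E$ with $\sum_{y'\in Ky}\|\xi_y-\xi_{y'}\|_1\le\delta/2$ for all $y$. Let $L\supset K$ be a symmetric tame set which contains $(y,y')$ whenever the supports of $\xi_y$ and $\xi_{y'}$ meet. Given a tame set $W\subset E$, call a nonempty set $F\subset W$ \emph{F\o lner} if $F\times F\subset L$ and $|KF\cap W|\le(1+\delta)|F|$. Let $W'$ be the union of the F\o lner sets.

We claim that $1_{W\setminus W'}\preccurlyeq\frac12 1_W$. For $t>0$ put $F_{z,t}=\{y\in W\mid\xi(y,z)>t\}$ and $B_{z,t}=(KF_{z,t}\cap W)\setminus F_{z,t}$. For $y\in W$ we have
\[
\sum_z\int_0^1 1_{F_{z,t}}(y)\,dt=1,\qquad \sum_z\int_0^1 1_{B_{z,t}}(y)\,dt\le\delta/2 .
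\]
If $y\in F_{z,t}\setminus W'$, then $|B_{z,t}|>\delta|F_{z,t}|$, and we let $y$ spread the mass $dt$ uniformly over $B_{z,t}$. Each point of $W\setminus W'$ then sends mass one, and each point of $W$ receives at most $\delta^{-1}\cdot\delta/2$. This proves the claim.

Choose a maximal family of F\o lner sets $F$ for which the sets $KF$ are disjoint, and let $W''$ be its union. By maximality $W'\subset L^3W''$. Hence $\mu(W)\le2\mu(W')\le C\mu(W'')$ for all means $\mu$, where $C$ does not depend on $W$ or $\mu$. Start with $W=E$, and repeatedly set $W''$ aside and replace $W$ by $W\setminus KW''$. After a number of rounds which does not depend on $\mu$, we have $\mu(W)\le\delta\mu(E)$. Let $\Gamma_1$ be the union of the sets put aside. Distinct chosen F\o lner sets are never $K$-adjacent, so the $K$-components of $\Gamma_1$ have at most $c$ points for some $c$. The discarded points have measure at most $\delta\mu(\Gamma_1)$. Thus $\mu(E\setminus\Gamma_1)\le2\delta\mu(E)$.

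Let $\Gamma_2$ be a maximal tame subset of $E$ with no two points $K^{c+1}$-related, and put $\Gamma=\Gamma_1\cup\Gamma_2$. This set is $K$-bounded by Lemma~\ref{lem:union}, and $1_E\preccurlyeq C'1_\Gamma$ for some $C'$. So any additive monotone $[0,\infty]$-valued map with $\mu(\Gamma)=1$ is a mean, and it satisfies $Q\mu(E\setminus\Gamma)<1$.

We now use \cite[Proposition 2.1]{OPR}. It states that in an ordered abelian semigroup, if $f$ is dominated by a multiple of $g$ and $\mu(f)<\mu(g)$ for all states $\mu$ normalized at $g$, then $(k+1)f\le kg$ for some $k$. We apply it to $f=Q\,1_{E\setminus\Gamma}$ and $g=1_\Gamma$, and rescale.
\end{proof}

\begin{prop}\label{prop:copies}
Let $E$ and $K$ be as in Lemma~\ref{lem:large}, and let $\varrho$ be the path metric of $K$ on $E$, with $\infty$ allowed as a value. Let $\mathcal P$ be a finite tame partition of $E$, let $\Omega$ be a finite set, and let $L,t\in\N$. Then there are a $K^L$-bounded tame set $\Gamma\subset E$ and tame maps $\gamma_w\colon E\setminus\Gamma\to\Gamma$, for $w\in\Omega$, which preserve the cells of $\mathcal P$ and satisfy
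\[
\varrho(\gamma_w(x),\gamma_{w'}(x'))>t\quad\text{whenever }(w,x)\ne(w',x').
\]
\end{prop}

\begin{proof}
Color $E$ so that distinct points of one color are at distance more than $2t$. Let $J$ be the number of pairs of colors, and put $Q=2^J(|\Omega|+4)+2$. Apply Lemma~\ref{lem:large} to the cells $P\in\mathcal P$ one after another. Each time, use a power of $K$ so high that the union of the sets chosen so far remains $K^L$-bounded, as in Lemma~\ref{lem:union}(1). Let $\Gamma$ be the final union. By Lemma~\ref{lem:round}, each $x\in E\setminus\Gamma$ can be given at least $Q-2$ points of $\Gamma$ in its own cell, with no point given twice.

For a fixed pair of colors, the pairs of points of those colors at distance at most $t$ are disjoint. Divide $\Gamma$ into blocks, namely those pairs which lie in $\Gamma$ and the remaining singletons, and represent each block by its first point. Give $(x,\text{block})$ the weight $\frac12$ for each point of the block that belongs to $x$. By Lemma~\ref{lem:round}, if every $x$ had at least $n$ points, then we can give every $x$ at least $n/2-2$ blocks, with no block given twice. Let $x$ keep just one of its points from each of its blocks. After doing this for all $J$ pairs of colors, each $x$ has at least $|\Omega|$ points left, and all remaining points are at distance more than $t$ from one another.
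\end{proof}

\section{From matchings to isometries}\label{sec:isom}

In this section $R$ is still principal and amenable. We let $\cB$ be a \emph{matrix bundle} over $R$, that is, a saturated Fell bundle whose restriction to $Y$ is a locally trivial bundle of algebras $M_n$. For $n=1$ this is just a twist. Every fiber of $\cB$ is a copy of $M_n$, and $\cB$ has continuous unitary sections over small bisections.

The algebra $A=C^*(R,\cB)$ equals the reduced algebra and is nuclear \cite{SW,Tak}. Trivializing $\cB$ over each orbit, we represent $A$ faithfully on $\ell^2(Y,\mathbb C^n)$. A section $a$ acts by the matrix $(a(y,x))$, and functions on $Y$ act diagonally.

The isometries constructed below combine the idea of property (SI) \cite{MS} with slowly decreasing weights on a Fock space, as in \cite{Voi,WZ}.

\begin{prop}\label{prop:isom}
Let $\cF\subset A$ be a finite set of contractions, each compactly supported in a bisection, and let $m\ge2$. There are $f\in C_c(Y)$ with $0\le f\le1$ and contractions $T_1,T_2\in A$ such that:
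\begin{enumerate}
\item the norms of $[f,a]$, $[f,T_j]$, $[T_j,a]f$ and $(T_i^*T_j-\delta_{ij})f$ are at most $8/m$, for $a\in\cF$ and $i,j\in\{1,2\}$;
\item $\kappa_{1-f}(\cF)$ lies in a subalgebra of $A$ of nuclear dimension at most $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a tame set $E$ and a symmetric tame set $K_0\subset R|_E$ which contains $E$ and a neighborhood of the supports of the elements of $\cF$. Put $\eta=m^{-2}$, and take $\xi$ from Lemma~\ref{lem:xi} for $E$, $K_0$ and $\eta$. Choose a symmetric tame $K\subset R|_E$ containing $K_0$ and $\{\xi>0\}$, with path metric $\varrho$. Let $B(x)$ be the closed ball of radius $m+1$ around $x$. Define
\[
\phi_x(y)=\xi(y,x)^{1/2},\qquad \psi_x(y)=\big(1-(\varrho(y,x)-1)_+/m\big)_+ .
\]
Then $\sum_x\phi_x^2=1$ on $E$ and $\psi_x\phi_x=\phi_x$, and $\psi_x$ is supported in the ball of radius $m$ around $x$.

\emph{Patterns.} Partition $E$ into finitely many small tame cells $P$ with the following data. Near $\overline P$, the bundle of unit fibers is trivialized, and there are homeomorphisms $\theta_1=\mathrm{id},\theta_2,\dots$ given by bisections, with unitary sections $\sigma_i(x)\in\cB_{(\theta_ix,x)}$. For $x\in P$ the points $\theta_ix$ enumerate $B(x)$, and whether $(\theta_ix,\theta_jx)\in K$ does not depend on $x$. Finally, for $a\in\cF$, the $M_n$-valued functions $\sigma_i(x)^*a(\theta_ix,\theta_jx)\sigma_j(x)$ vary by less than $\eta$ on $P$.

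Apply Proposition~\ref{prop:copies} to this partition, with $L=4m+3$ and $t=2m+2$, and with $\Omega$ the set of words in $\{1,2\}$ of lengths $1,\dots,m$. The balls $B(\gamma_wx)$ are pairwise disjoint; we call them \emph{copies}. For $x\in P\setminus\Gamma$, choose a unitary $\lambda\in\cB_{(\gamma_wx,x)}$ which implements the identity of $M_n$ in the trivialization over $P$. We do this continuously on each of finitely many tame pieces. Let $\tau_{w,x}$ be the partial isometry from $\ell^2(B(x),\mathbb C^n)$ onto $\ell^2(B(\gamma_wx),\mathbb C^n)$ whose entry at $(\theta_i\gamma_wx,\theta_ix)$ is $\sigma_i(\gamma_wx)\lambda\sigma_i(x)^*$. If $a\in\cF$ and $\zeta$ is supported within distance $m$ of $x$, then
\begin{equation}\label{eq:intertwine}
\|(\tau_{w,x}a-a\tau_{w,x})\zeta\|\le2\eta\|\zeta\| .
\end{equation}
Indeed, the relevant matrix has entries of norm less than $\eta$, and at most two nonzero entries in each row and column.

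\emph{Discontinuous isometries.} On $E$, let $\chi$ be the indicator function of $\{\varrho(\cdot,\Gamma)\ge m+2\}$, and let $e_0=\min\big(1,(\varrho(\cdot,\Gamma)-m-2)_+/m\big)$. Extend both by zero. The function $\chi$ vanishes on all copies, and equals one at all points within one step of $\{e_0>0\}$. If $\chi\phi_x\ne0$, then $x\notin\Gamma$. With $x$ ranging over $E\setminus\Gamma$, put
\begin{align*}
e&=e_0+\sum_{x}\sum_{w}\Big(1-\frac{|w|}m\Big)\tau_{w,x}\,e_0\psi_x\,\tau_{w,x}^*,\\
S_j&=\sum_x\tau_{j,x}\phi_x\chi+\sum_x\sum_{|w|<m}\tau_{jw,x}\tau_{w,x}^* .
\end{align*}
Then $e$ is a tame function with values in $[0,1]$. We have $\var_K(e)\le2/m$, because $\tau_{w,x}$ comes from an isomorphism of graphs and $e$ vanishes on the outer sphere of each copy.

Since the copies are disjoint, $S_1$ and $S_2$ are partial isometries with orthogonal ranges. Their common initial projection is the sum of $\chi$ and the indicator functions of the copies with $|w|<m$. Hence $S_i^*S_je=\delta_{ij}e$. Moreover,
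\[
[S_j,e]=\frac1m\Big(\sum_x\tau_{j,x}\phi_xe_0+\sum_x\sum_{|w|<m}\tau_{jw,x}e_0\psi_x\tau_{w,x}^*\Big),
\]
which has norm at most $1/m$.

Let $a\in\cF$. If $\zeta$ is supported in $\{e_0>0\}$, then
\[
[S_j,a]\zeta=\sum_x\tau_{j,x}[\phi_x,a]\zeta+\sum_x(\tau_{j,x}a-a\tau_{j,x})\phi_x\zeta .
\]
In each sum the terms lie in different copies. Since $a$ is supported in a bisection in $K_0$, and $\sum_x|\phi_x(y)-\phi_x(y')|^2<\eta$ for $(y,y')\in K_0$, the first sum has norm at most $\sqrt\eta\|\zeta\|$. By \eqref{eq:intertwine}, the second has norm at most $2\eta\|\zeta\|$. If instead $\zeta$ is supported in the part of $\{e>0\}$ which lies in the copies, then two applications of \eqref{eq:intertwine} in each copy give $\|[S_j,a]\zeta\|\le4\eta\|\zeta\|$. Thus $\|[S_j,a]e\|\le7/m$.

\emph{Removing the discontinuities.} The operators $S_j$ are given by bounded sections with relatively compact support. There is a thin set $Z$ such that $e$ is continuous off $Z$ and these sections are continuous off $s^{-1}(Z)$. The set $\Gamma'=\{\varrho(\cdot,\Gamma)\le2m+1\}$ is $K$-bounded, say with components of size at most $c$.

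Compact translates of $Z$ are thin. So Lemmas~\ref{lem:union}(2) and~\ref{lem:cutoff} provide $\beta\in C_c(Y)$, equal to one near $Z$, with $K^{c+1}$-bounded support and with arbitrarily small variation along $K$ and along the supports of the $S_j$. Put $u=1-\beta$ and $v=\min(1,mu)$. We may arrange that the commutators of $u$ and $v$ with $S_1$, $S_2$ and $\cF$ have norm at most $1/m$. Then $f=eu$ lies in $C_c(Y)$, and $T_j=S_jv$ lies in $A$. The estimates above, together with $(1-v^2)u\le1/m$, give (1).

For (2), let $V$ be the set of interior points of $E$ at which $f<1$. It is contained in $\Gamma'\cup\supp\beta$, so it is $K$-bounded by Lemma~\ref{lem:union}(1). The interior of $K_0\cap R|_V$ therefore generates an open subgroupoid $R_V$ with orbits of bounded size, and $\kappa_{1-f}(\cF)\subset C^*(R_V,\cB)$. This algebra is subhomogeneous. Its irreducible representations of dimension $jn$ are parametrized by $V_j/R_V$, where $V_j$ is the set of points with orbits of size $j$. This quotient is locally homeomorphic to $V_j$ (compare \cite{GWY,CDGHV}), so its dimension is at most $d$. Now apply Theorem~\ref{thm:known}(3).
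\end{proof}

\begin{thm}\label{thm:principal}
If $R$ is principal and amenable, $\dim Y\le d$, and $\cB$ is a matrix bundle over $R$, then $\dimnucone C^*(R,\cB)\le d+3$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:isom} to increasing finite sets $\cF_m$ whose union has dense span, with $m\to\infty$. We obtain elements $f=(f_m)$, $T_1$ and $T_2$ of $A_\infty$. The element $f$ is central in $C^*(A,f,T_1,T_2)$. Let $I$ be the ideal which it generates. In $M(I)$, the $T_j$ are isometries with orthogonal ranges which commute with $A$. The algebra they generate contains $\mathcal O_\infty$ unitally, so $fA$ lies in the image of a homomorphism $C_0(0,1]\otimes A\otimes\mathcal O_\infty\to I$.

Fix $(\cF,\eps)$ with $\cF\subset\bigcup_m\cF_m$. For large $m$, the map $\kappa_{f_m}$ is $2$-approximable, by Theorem~\ref{thm:known}(4) and Lemma~\ref{lem:approx}(2). The map $\kappa_{1-f_m}$ is $(d+1)$-approximable by Lemma~\ref{lem:approx}(1). Their sum converges pointwise to the identity.
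\end{proof}

\section{Groupoids with open isotropy}

In this section, $G$ is an \'etale groupoid with $\dim X\le d$ whose isotropy subgroupoid $N$ is open. Then $R=G/N$ is a principal \'etale groupoid over $X$, and $C^*(N)$ is a $C_0(X)$-algebra with fibers $C^*(N_x)$.

We say that a group is of \emph{type $(n,h)$} if each of its finitely generated subgroups has an abelian subgroup of index at most $n$ and of torsion-free rank at most $h$.

\begin{prop}\label{prop:abelian}
If $G$ is amenable and its isotropy is open and of type $(n,h)$, then $\dimnucone C^*(G)\le n(d+h+3)$.
\end{prop}

\begin{proof}
Let $H$ be finitely generated of type $(n,h)$. Its irreducible representations have dimension at most $n$. If $H_0\lhd H$ is abelian of finite index, then $C^*(H)$ is a $C(\widehat{H_0}/H)$-algebra with finite dimensional fibers, so $\dimnuc C^*(H)\le h$. Both properties pass to direct limits, and hence to the algebras $C^*(N_x)$.

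Let $D$ be the image of $C^*(N)$ in $A=C^*(G)$, and let $Y_j$ be its space of $j$-dimensional irreducible representations. Then $Y_j$ is empty for $j>n$. The canonical map $Y_j\to X$ has fibers of dimension at most $h$. Hurewicz's theorem, applied to compact subsets of $Y_j$, gives $\dim Y_j\le d+h$.

Let $D_j$ be the common kernel of the irreducible representations of $D$ of dimension less than $j$. A bisection of $G$ implements an isomorphism between two ideals of $D$, so it preserves dimensions of representations. Hence $A_j=\overline{D_jA}$ is an ideal, and $A=A_1\supset\dots\supset A_{n+1}=0$.

For an open bisection $U$ of $R$, let $A_U\subset A$ be the closed span of the functions supported in its preimage in $G$. The images of the spaces $\overline{D_jA_U}$ in $A_j/A_{j+1}$ have dense span, and form a saturated Fell bundle over the inverse semigroup of open bisections of $R$. Its unit fiber is $j$-homogeneous, with spectrum a closed subset $Y'\subset Y_j$. The groupoid of germs of the induced action on $Y'$ is $R\ltimes Y'$, which is principal and amenable. Such a Fell bundle comes from a Fell bundle over the groupoid of germs with the same full $C^*$-algebra \cite[Sections 5 and 6]{BuMe}, and the latter is a matrix bundle. So $\dimnucone(A_j/A_{j+1})\le d+h+3$ by Theorem~\ref{thm:principal}. Now sum over $j$.
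\end{proof}

For polynomial growth we use the theorem of Austad and B\"onicke \cite{AuB}, with tame sets in place of compact open sets. We recall their argument.

\begin{lem}\label{lem:carving}
Suppose $R$ has polynomial growth of degree at most $p$. If $E$ is tame and $K\subset R|_E$ is symmetric and tame with $E\subset K$, then $E$ is a union of $p+1$ tame $K$-bounded sets.
\end{lem}

\begin{proof}
Say $|K^jx|\le Cj^p$ for $j\ge1$. For large $L$ define $\delta$ by $(1+\delta)^L=2CL^p$, so that $\delta=O(L^{-1}\log L)$. Let $W\subset E$ be tame. Go through its points $x$, using a coloring in which points of one color are not $K^{2L}$-related, and let $W'$ denote the part of $W$ not yet removed. If $x\in W'$, there is $j<L$ with $|K^{j+1}x\cap W'|\le(1+\delta)|K^jx\cap W'|$. Call $K^jx\cap W'$ a cluster, call the rest of $K^{j+1}x\cap W'$ its shell, and remove both.

The union of the clusters is $K$-bounded. The union $W^+$ of the shells satisfies $|W^+\cap K^jy|\le\delta|W\cap K^{j+2L}y|$ for all $j\ge0$ and all $y$. Start with $W=E$ and repeat with $W^+$. After $p+1$ passes, the remainder has at most $\delta^{p+1}C(2L(p+1))^p$ points in any singleton. This is less than one for large $L$.
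\end{proof}

\begin{prop}\label{prop:poly}
If $G$ has open isotropy and polynomial growth of degree at most $p$, then $\dimnucone C^*(G)\le(p+1)(d+1)^2\nu(p)$.
\end{prop}

\begin{proof}
By Gromov's theorem and the Bass--Guivarc'h formula, finitely generated subgroups of $N_x$ are virtually nilpotent of Hirsch length at most $p$. Hence $\dimnucone C^*(N)\le(d+1)\nu(p)$, by Theorem~\ref{thm:known}.

Let $\cF$ be a finite set of elements compactly supported in bisections, and let $m\in\N$. For each $l=0,\dots,d$ we work with the tame sets of $R$ defined by $\cU_l$. Choose tame $E_l$ and $K_l$ as in Lemma~\ref{lem:carving}, with $K_l$ containing the images in $R$ of the supports of $\cF$. Cover $E_l$ by $K_l^{2m+1}$-bounded tame sets $\Gamma_{l,0},\dots,\Gamma_{l,p}$. Put $\psi_{l,i}=(1-\varrho(\cdot,\Gamma_{l,i})/m)_+$ on $E_l$, where $\varrho$ is the path metric of $K_l$, and extend by zero.

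The set $\{\psi_{l,i}>0\}$ is $K_l$-bounded. Choosing the first point of each component, we write it as a finite disjoint union of towers $\theta_{U_1}(P)\sqcup\dots\sqcup\theta_{U_k}(P)$. Here $P$ is tame, the $U_j$ are bisections of $G$ with $\overline P\subset s(U_j)$, and the components are the sets $\{\theta_{U_1}x,\dots,\theta_{U_k}x\}$ for $x\in P$. The sets $U_jN|_{P^o}U_{j'}^{-1}$ together form an open subgroupoid of $G$, whose algebra is a direct sum of algebras $M_k\otimes C^*(N|_{P^o})$. Let $B_{l,i}$ be its image in $C^*(G)$. Let $Z_l$ be a thin set which contains, for all $i$, the discontinuities of $\psi_{l,i}$ and the sets $\theta_{U_j}(\partial P)$.

By Lemma~\ref{lem:generic}, no orbit meets all of $Z_0,\dots,Z_d$. So Lemma~\ref{lem:cutoff} gives functions $\beta_l$, equal to one near $Z_l$, with $\var_{K_l}(\beta_l)\le1/m$ and $\prod_l\beta_l=0$. The functions $g_{l,i}=\psi_{l,i}(1-\beta_l)$ are continuous, and their sum $g$ is at least one on $\bigcap_lE_l$. Put $f_{l,i}=g_{l,i}/\max(1,g)$. Then $\kappa_{f_{l,i}}(\cF)\subset B_{l,i}$. The variation of $f_{l,i}$ along the supports of $\cF$ is at most $C/m$, where $C$ depends only on $p$ and $d$. Hence $\sum_{l,i}\kappa_{f_{l,i}}(a)\to a$ for $a\in\cF$ as $m\to\infty$. Now apply Lemma~\ref{lem:approx}(1).
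\end{proof}

\section{Flags of loops}

We now turn to groupoids whose isotropy is not open. For $g\in G$, let $\theta_g$ denote the germ at $s(g)$ of $\theta_U$, where $U$ is any open bisection containing $g$.

\begin{defn}
A \emph{flag} of length $k$ at $x\in X$ is a sequence $g_1,\dots,g_k$ in the isotropy group of $x$ such that, for each $i$, there are points arbitrarily close to $x$ which are fixed by $\theta_{g_1},\dots,\theta_{g_{i-1}}$ and moved by $\theta_{g_i}$. The \emph{depth} of $G$ is the supremum of the lengths of its flags.
\end{defn}

Depth zero means exactly that the isotropy is open. Until Theorem~\ref{thm:reduction}, we assume that $G$ has depth at most $k$, where $k\ge1$, and that $\dim X\le d$. For a compact set $K\subset G$, let $Z(K)$ be the set of points which carry a flag of length $k$ with entries in $K$.

Write $K$ as a union of compact pieces $K_j\subset U_j$. For $J=(j_1,\dots,j_k)$, let $Z_J$ be the set of $x\in\bigcap_is(K_{j_i})$ at which the arrows of $U_{j_1},\dots,U_{j_k}$ form a flag. The conditions defining a flag are closed. So each $Z_J$ is compact, and so is $Z(K)=\bigcup_JZ_J$. Conjugating flags shows that $LZ(K)\subset Z(LKL^{-1})$ for compact $L$.

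\begin{lem}\label{lem:closed}
For each compact $K$ there are an open subgroupoid $G_0\supset G|_{Z(K)}$ and a closed invariant subset $F$ of its unit space such that $Z(K)\subset F$ and $G_0|_F$ has depth at most $k-1$.
\end{lem}

\begin{proof}
Put $Z=Z(K)$. For $x\in Z$ with a flag $g_1,\dots,g_k$, let $\Phi_x$ be the germ at $x$ of the common fixed set of the $\theta_{g_i}$. The flag cannot be extended, so every loop at $x$ fixes $\Phi_x$ pointwise. Hence $\Phi_x$ does not depend on the flag, and $\theta_g(\Phi_{s(g)})=\Phi_{r(g)}$ for $g\in G|_Z$.

Take an open neighborhood of $x$ which misses those $Z_J$ that do not contain $x$. Shrink it so that the fixed sets belonging to the remaining $J$ are defined and coincide on it. This common fixed set then represents $\Phi_{x'}$ at every point $x'\in Z$ of the neighborhood. Choose finitely many such neighborhoods $V_i$, with fixed sets $\Phi_i$, and compact sets $C_i\subset V_i$ whose interiors cover $Z$. Let $V$ be the set of $y\in\bigcup_iC_i^o$ at which all those $\Phi_i$ with $y\in C_i$ have the same germ. Then $V$ is open and contains $Z$. The $\Phi_i$ glue to a closed subset $\Phi$ of $V$, which is locally the common fixed set of finitely many bisections.

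Let $G_0$ consist of the $g\in G|_V$ for which $\theta_g$ carries the germ of $\Phi$ at $s(g)$ onto its germ at $r(g)$. This is an open subgroupoid containing $G|_Z$. The boundary $F$ of $\Phi$ in $V$ is closed and $G_0$-invariant. It contains $Z$, because $\theta_{g_k}$ moves points arbitrarily close to $x$.

Let $g'_1,\dots,g'_j$ be a flag for $G_0|_F$ at $y$. The bisections which define $\Phi$ near $y$ all fix $y$. Since $y$ is not an interior point of $\Phi$, one of them moves points arbitrarily close to $y$. Let $g'_0$ be its loop at $y$. As $\theta_{g'_0}$ fixes $F$ near $y$, the sequence $g'_0,g'_1,\dots,g'_j$ is a flag for $G$. Thus $j\le k-1$.
\end{proof}

The next lemma is a version of van Douwen's coloring theorem \cite{vD}.

\begin{lem}\label{lem:color}
Let $U$ be an open bisection, and let $C\subset s(U)$ be a compact set on which $\theta=\theta_U$ has no fixed points. Then $C$ is covered by $2d+3$ open sets $O\subset s(U)$ with $\theta(O)\cap O=\varnothing$.
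\end{lem}

\begin{proof}
Call a subset of $s(U)$ free if it is disjoint from its image. A compact free set has a free open neighborhood. Write $C$ as a finite union of compact free sets, and add these one at a time. Suppose the union so far is covered by compact free sets $C_1,\dots,C_{2d+3}$. After passing to free neighborhoods and then to a closed shrinking, we may assume that this cover has multiplicity at most $d+1$. If $C'$ is the next free set, the relatively open sets $C'\setminus(\theta(C_j)\cup\theta^{-1}(C_j))$ then cover $C'$. Shrink them to a closed cover $(C'_j)$ of $C'$. The sets $C_j\cup C'_j$ are free.
\end{proof}

Fix an increasing sequence of symmetric compact sets $K_n\subset G$ such that every compact set is contained in one of them. Write $A=C^*(G)$.

\begin{lem}\label{lem:limit}
Let $e_n\colon X\to[0,1]$ be continuous functions such that $e_n=0$ near $Z(K_n)$ and $\var_{K_n}(e_n)\to0$, and put $e=(e_n)$. Then there is a second countable locally compact Hausdorff $G$-space $Y$ such that $\dim Y\le d$, the groupoid $G\ltimes Y$ has depth at most $k-1$, and $eA$ lies in the image of a homomorphism $C^*(G\ltimes Y)\to A_\infty$.
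\end{lem}

\begin{proof}
Let $\cC_0$ be the set of bounded sequences $(f_n)$ in $C_c(X)$, supported in a common compact set, such that for each $m$ we have $\supp f_n\cap Z(K_m)=\varnothing$ for large $n$. Let $\cC$ be the closure of its image in $C_0(X)_\infty$. This is a $C_0(X)$-algebra containing $eC_0(X)$. The bisections of $G$ act on it termwise, because $LZ(K)\subset Z(LKL^{-1})$. It is an ideal in a quotient of $C(\beta(\N\times X^+))$, so $\dimnuc\cC\le d$.

Fix a countable basis of open bisections $U$. Let $M(U)\subset s(U)$ be the open set of points moved by $\theta_U$. Let $J(U)\lhd\cC$ be the closure of the set of sequences in $\cC_0$ which are supported in a common compact subset of $s(U)$ and satisfy $\supp f_n\subset M(U)$. We make two observations.

(a) \emph{$J(U)$ is the closed span of the $f\in C_c(s(U))\cC$ with $f\cdot\theta_U(f)=0$.} Indeed, the representatives of such an $f$ tend to zero uniformly on the fixed set of $\theta_U$, so $f\in J(U)$. Conversely, by Lemma~\ref{lem:color} and termwise partitions of unity, each sequence in the definition of $J(U)$ is a sum of $2d+3$ such elements.

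(b) \emph{Let $W=s(U_1)\cap\dots\cap s(U_k)$. Every $f\in C_c(W)\cC_0$ is a sum $f^{0}+\dots+f^{k}$ in $\cC$, with $f^{0}\in J(U_k)$ and $f^{i}J(U_i)\subset\sum_{j<i}J(U_j)$ for $i\ge1$.} Indeed, for large $n$ the arrows of $U_1,\dots,U_k$ do not form a flag at any point of $\supp f_n$. So this support is covered by $M(U_k)$ and the open sets
\[
O_i=W\setminus\overline{M(U_i)\setminus\textstyle\bigcup_{j<i}M(U_j)},\qquad 1\le i\le k .
\]
Decompose $f_n$ by a partition of unity subordinate to this cover. The required inclusions follow from $O_i\cap M(U_i)\subset\bigcup_{j<i}M(U_j)$, again by partitions of unity.

We now build an increasing sequence of separable subalgebras $C_m\subset\cC$ containing $eC_0(X)$. At each step we adjoin the following elements:
\begin{itemize}
\item the translates of $C_m$ by the bisections in the basis, and its products with $C_0(X)$;
\item the summands needed in (a) to approximate a dense subset of each $C_m\cap J(U)$;
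\item summands in the ideals $J(U_j)$ for a dense subset of each $C_m\cap\sum_jJ(U_j)$;
\item the summands needed in (b) to approximate a dense subset of each $C_c(W)C_m$.
\end{itemize}
We then enlarge the result to a separable algebra of nuclear dimension at most $d$, using Theorem~\ref{thm:known}(1). The closure $C=C_0(Y)$ of the union is an invariant $C_0(X)$-subalgebra, so $Y$ is a $G$-space, and $\dim Y\le d$. For any ideal $J$ of $\cC$ we have $C\cap J=\overline{\bigcup_mC_m\cap J}$. Therefore $C\cap\sum_jJ(U_j)=\sum_j(C\cap J(U_j))$, and by (a) the ideal $C\cap J(U)$ corresponds to the open set of points of $Y$ moved by $U$.

Suppose that $U_1,\dots,U_k$ define a flag for $G\ltimes Y$ at $y$. Take $f\in C_c(W)C$ with $f(y)=1$, and approximate it by a sum as in (b) with summands in $C$. Some $f^{i}$ is nonzero at $y$. If $i=0$, then $U_k$ moves $y$. If $i\ge1$, then every point near $y$ which is moved by $U_i$ is also moved by some $U_j$ with $j<i$. Both cases contradict the definition of a flag. So the depth is at most $k-1$.

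Finally, a function $f\in C_c(s(U))C$ defines a function on the bisection of $G\ltimes Y$ lying over $U$. Send it to the class of the sequence $(f_n\circ s|_U)$ in $C_c(U)\subset A$. This is a covariant representation, so it integrates to a homomorphism on $C^*(G\ltimes Y)$. Its image contains $ae=ea$ for all $a\in C_c(U)$.
\end{proof}

\begin{thm}\label{thm:reduction}
Let $\mathfrak G$ be a class of \'etale groupoids which is closed under passing to open subgroupoids, closed invariant restrictions and transformation groupoids. Suppose that $\dimnucone C^*(G)\le c$ whenever $G\in\mathfrak G$ has open isotropy and $\dim G^{(0)}\le d$. Then
\[
\dimnucone C^*(G)\le2^kc
\]
whenever $G\in\mathfrak G$ has depth at most $k$ and $\dim G^{(0)}\le d$.
\end{thm}

\begin{proof}
We use induction on $k$. Let $k\ge1$, and put $c'=2^{k-1}c$. Fix $\eps>0$ and a finite set $\cF$ of elements compactly supported in bisections. We may assume that $K_1$ contains their supports.

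Fix $n$ and put $Z=Z(K_n^{2n+1})$, so that $K_n^nZ(K_n)\subset Z$. Apply Lemma~\ref{lem:closed} to $Z$, obtaining $G_0$, its unit space $V$, and $F$. The image of $K_n\setminus G_0$ under $(r,s)$ is compact and misses $Z\times Z$. Hence $Z$ has an open neighborhood $V'\subset V$ with $K_n\cap G|_{V'}\subset G_0$. By Lemma~\ref{lem:cutoff}, there is $\beta\in C_c(V')$ with values in $[0,1]$, equal to one near $Z(K_n)$, and with $\var_{K_n}(\beta)\le1/n$.

Let $B$ be the image of $C^*(G_0)$ in $A$, and let $I\lhd B$ be the ideal generated by $C_0(V\setminus F)$. Then $\kappa_\beta(\cF)\subset B$. The algebra $B/I$ is a quotient of $C^*(G_0|_F)$, so $\dimnucone(B/I)\le c'$ by induction. Apply Lemma~\ref{lem:cutoff} in $G_0$ to compact subsets of the invariant open set $V\setminus F$. This gives an approximate unit of $I$ in $C_c(V\setminus F)$ whose variation along each compact subset of $G_0$ tends to zero. In particular, it is quasicentral in $B$. By Lemma~\ref{lem:approx}(3), it has a member $u$ such that $\kappa_{\beta(1-u)}$ is $c'$-approximable on $(\cF,\eps)$, and such that $u$ has variation at most $1/n$ along $K_n\cap G|_{\supp\beta}$.

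Put $e_n=1-\beta(1-u)$. Since $Z(K_n)\subset F$, this function vanishes near $Z(K_n)$. If an arrow of $K_n$ has one end outside $\supp\beta$, then $\beta\le1/n$ at both ends. Hence $\var_{K_n}(e_n)\le2/n$.

Now let $n$ vary. By Lemma~\ref{lem:limit}, the induction hypothesis and Lemma~\ref{lem:approx}(2), the map $\kappa_{e_n}$ is $c'$-approximable on $(\cF,\eps)$ for large $n$. So is $\kappa_{1-e_n}$, by construction. Their sum converges pointwise to the identity, and therefore $\dimnucone A\le2c'$.
\end{proof}

\section{The main result}

We say that $G$ is \emph{of class $C^1$} if $X$ is a $C^1$ manifold and all the maps $\theta_U$ are $C^1$. In this case the depth is controlled by the isotropy groups. For a single map, the mechanism is familiar from the theory of virtual periods \cite{CMY}.

\begin{lem}\label{lem:smooth}
Let $G$ be of class $C^1$ over a manifold of dimension $q$. Suppose that all finitely generated subgroups of its isotropy groups are virtually polycyclic of Hirsch length at most $h$. Then $G$ has depth at most $q+h$.
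\end{lem}

\begin{proof}
Let $g_1,\dots,g_k$ be a flag at a point, which we take to be $0\in\R^q$. Put $H_i=\langle g_1,\dots,g_i\rangle$, and let $Dg$ be the derivative of $\theta_g$ at $0$. It suffices to show that, from $H_{i-1}$ to $H_i$, either the Hirsch length increases or the space of vectors fixed by the derivatives becomes smaller.

Suppose that neither happens. Then $H_{i-1}$ has finite index in $H_i$. Let $H'$ be its normal core, which is finitely generated. Let $Q$ be the germ of the fixed set of $H'$, let $W\subset\R^q$ be the space of vectors fixed by $DH'$, and let $P$ be a linear projection onto $W$. The finite group $\Lambda=H_i/H'$ acts on the germ $Q$, and it acts linearly on $W$. For $x\in Q$ near $0$, define
\[
\Psi(x)=\frac1{|\Lambda|}\sum_{g\in\Lambda}(Dg|_W)^{-1}P\,\theta_g(x) .
\]
Then $\Psi(\theta_gx)=Dg\,\Psi(x)$.

Since $\theta_g$ is $C^1$, we have $\theta_gx-\theta_gy=Dg(x-y)+o(|x-y|)$ as $x,y\to0$. Applying this to generators of $H'$ shows that $P(x-y)=x-y+o(|x-y|)$ for $x,y\in Q$. Applying it to coset representatives then gives
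\[
\Psi(x)-\Psi(y)=x-y+o(|x-y|).
\]
So $\Psi$ is injective near $0$. If $x$ is near $0$ and fixed by $H_{i-1}$, then $\Psi(x)$ is fixed by $DH_{i-1}$, and hence by $DH_i$. By injectivity, $\theta_{g_i}x=x$. This contradicts the definition of a flag.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a second countable \'etale groupoid, not necessarily Hausdorff, of depth at most $k$ and with $\dim G^{(0)}\le d$.
\begin{enumerate}
\item If $G$ is amenable and its isotropy groups are of type $(n,h)$, then
\[
\dimnucone C^*(G)\le2^kn(d+h+3).
\]
\item If $G$ has polynomial growth of degree at most $p$, then
\[
\dimnucone C^*(G)\le2^k(p+1)(d+1)^2\nu(p).
\]
\end{enumerate}
If $G$ is of class $C^1$ over a manifold of dimension $d$, then the assumption on the depth holds automatically, with $k=d+h$ in (1) and $k=d+p$ in (2).
\end{thm}

\begin{proof}
The conditions in (1) and in (2) pass to open subgroupoids, closed invariant restrictions and transformation groupoids. So the estimates follow from Theorem~\ref{thm:reduction} together with Propositions~\ref{prop:abelian} and~\ref{prop:poly}. The last statement is Lemma~\ref{lem:smooth}; in case (2) its hypothesis holds by Gromov's theorem, as in the proof of Proposition~\ref{prop:poly}.
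\end{proof}

\begin{cor}\label{cor:cat0}
Let $\Lambda$ act properly and cocompactly by isometries on a proper CAT(0) space. For every amenable $C^1$ action of $\Lambda$ on a manifold $X$, the crossed product $C_0(X)\rtimes\Lambda$ has finite nuclear dimension.
\end{cor}

\begin{proof}
The stabilizers are amenable, so they are finitely generated and virtually abelian \cite{AB}. The ranks of abelian subgroups of $\Lambda$ and the orders of its finite subgroups are bounded \cite[Chapter II]{BH}. In a stabilizer, the centralizer $C$ of a normal free abelian subgroup of finite index has bounded index, by Minkowski's theorem. By Schur's theorem, $C$ is an extension of a free abelian group of bounded rank by a finite group, whose order is bounded. So $C$ has boundedly many generators, each with boundedly many conjugates, and its center has bounded index. Thus all stabilizers are of one type $(n,h)$, and Theorem~\ref{thm:main} applies.
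\end{proof}

\section{Foliations of arbitrary dimension}

Let $\mathfrak F$ be a foliation of codimension $q$ on a second countable manifold $M$, whose transition maps are $C^1$ in the transverse direction. Let $G_{\mathfrak F}$ be the restriction of the holonomy groupoid to a complete transversal. This is an \'etale groupoid of class $C^1$ over a manifold of dimension $q$. Its isotropy groups are the holonomy groups of the leaves, and $C^*_r(G_{\mathfrak F})$ is Morita equivalent to the foliation algebra $C^*_r(M,\mathfrak F)$ \cite{Con,HS}.

We say that $\mathfrak F$ is \emph{amenable}, or has \emph{polynomial growth of degree at most $p$}, if $G_{\mathfrak F}$ has that property. When $M$ is compact and carries a leafwise Riemannian metric, the growth condition holds if all balls of radius $t\ge1$ in the holonomy covers of the leaves have volume at most $Ct^p$.

For holonomy groups, the bound on the index in Theorem~\ref{thm:main} is automatic.

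\begin{lem}\label{lem:index}
There is a number $n(q,h)$ with the following property. If $H$ is a finitely generated virtually abelian group of germs of $C^1$ diffeomorphisms at $0\in\R^q$, of rank at most $h$, then $H$ has an abelian subgroup of index at most $n(q,h)$.
\end{lem}

\begin{proof}
Let $C$ be the centralizer of a normal free abelian subgroup of finite index. Its index is bounded in terms of $h$, by Minkowski's theorem, and $[C,C]$ is finite, by Schur's theorem. A finite group of $C^1$ germs is linearizable, so the derivative $D$ is injective on $[C,C]$. A virtually solvable subgroup of $\mathrm{GL}_q(\mathbb C)$ has a triangularizable subgroup of index bounded in terms of $q$ \cite[Theorem 3.6 and Corollary 10.11]{Weh}. Let $C_0\subset C$ be the preimage of such a subgroup of $DC$. Then $D[C_0,C_0]$ is finite and unipotent, hence trivial. So $C_0$ is abelian.
\end{proof}

\begin{thm}\label{thm:foliation}
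Let $(M,\mathfrak F)$ be a transversely $C^1$ foliation of codimension $q$.
\begin{enumerate}
\item Suppose that the finitely generated subgroups of the holonomy groups are virtually abelian of rank at most $h$. Then $C^*_r(M,\mathfrak F)$ has finite nuclear dimension if and only if it is nuclear, if and only if $\mathfrak F$ is amenable. In that case
\[
\dimnucone C^*_r(M,\mathfrak F)\le2^{q+h}\,n(q,h)\,(q+h+3),
\]
and the factor $n(q,h)$ can be omitted when the holonomy groups are abelian.
\item If $\mathfrak F$ has polynomial growth of degree at most $p$, then
\[
\dimnucone C^*_r(M,\mathfrak F)\le2^{q+p}(p+1)(q+1)^2\nu(p).
\]
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $C^*_r(M,\mathfrak F)$ is Morita equivalent to a quotient of $C^*(G_{\mathfrak F})$. So the estimates follow from Theorem~\ref{thm:main} and Lemma~\ref{lem:index}. Finite nuclear dimension implies nuclearity, and nuclearity of $C^*_r(G_{\mathfrak F})$ implies amenability \cite{BuMa}.
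\end{proof}

We end by showing that some restriction on the holonomy is needed in (1).

\begin{eg}\label{eg:wreath}
Let $\lambda>0$ be transcendental. The maps $x\mapsto x+1$ and $x\mapsto\lambda x$ generate a copy of $\Z\wr\Z$, which acts analytically on the circle $\R\cup\{\infty\}$. The fundamental group of a closed surface of genus two maps onto $\Z\wr\Z$. The suspension of the resulting action is an analytic foliation of codimension one on a closed $3$-manifold. By analyticity, $G_{\mathfrak F}$ is the transformation groupoid of the action of $\Z\wr\Z$, which is Hausdorff and amenable. Since $\infty$ is a fixed point, $C^*_r(G_{\mathfrak F})$ has $C^*(\Z\wr\Z)$ as a quotient. That algebra has infinite nuclear dimension \cite[Theorem C]{EW}, and hence so does $C^*_r(M,\mathfrak F)$.
\end{eg}

\begin{thebibliography}{99}

\bibitem{AB} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).

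\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, 2000.

\bibitem{AuB} A. Austad and C. B\"onicke, \emph{Polynomial growth and dynamic asymptotic dimension}, arXiv:2611.21133.

\bibitem{BBW} A. Bernshteyn, M. Bowen and F. Weilacher, \emph{Measurable matchings in unbalanced graphs}, arXiv:2606.11558.

\bibitem{BL} C. B\"onicke and K. Li, \emph{Nuclear dimension of subhomogeneous twisted groupoid $C^*$-algebras and dynamic asymptotic dimension}, Int. Math. Res. Not. (2024).

\bibitem{BGSW} J. Bosa, J. Gabe, A. Sims and S. White, \emph{The nuclear dimension of $\mathcal O_\infty$-stable $C^*$-algebras}, Adv. Math. 401 (2022).

\bibitem{BKS} M. Bowen, G. Kun and M. Sabok, \emph{Perfect matchings in hyperfinite graphings}, arXiv:2106.01988.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

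\bibitem{BGHL} K. A. Brix, J. Gonzales, J. B. Hume and X. Li, \emph{On Hausdorff covers for non-Hausdorff groupoids}, arXiv:2503.23203.

\bibitem{BuMa} A. Buss and D. Mart\'inez, \emph{Essential groupoid amenability and nuclearity of groupoid $C^*$-algebras}, arXiv:2501.01775.

\bibitem{BuMe} A. Buss and R. Meyer, \emph{Inverse semigroup actions on groupoids}, Rocky Mountain J. Math. 47 (2017).

\bibitem{CMY} S.-N. Chow, J. Mallet-Paret and J. Yorke, \emph{A periodic orbit index which is a bifurcation invariant}, Lecture Notes in Math. 1007, 1983.

\bibitem{Con} A. Connes, \emph{A survey of foliations and operator algebras}, Proc. Sympos. Pure Math. 38, 1982.

\bibitem{CDGHV} K. Courtney, A. Duwenig, M. Georgescu, A. an Huef and M. G. Viola, \emph{Alexandrov groupoids and the nuclear dimension of twisted groupoid $C^*$-algebras}, arXiv:2211.00547.

\bibitem{vD} E. van Douwen, \emph{$\beta X$ and fixed-point free maps}, Topology Appl. 51 (1993).

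\bibitem{EW} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv:2408.07223.

\bibitem{ET} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem{EFR} U. Enstad, G. Favre and S. Raum, \emph{Free actions of polynomial growth Lie groups and classifiable $C^*$-algebras}, arXiv:2307.15013.

\bibitem{Exe} R. Exel, \emph{Inverse semigroups and combinatorial $C^*$-algebras}, Bull. Braz. Math. Soc. 39 (2008).

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017).

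\bibitem{HS} M. Hilsum and G. Skandalis, \emph{Stabilit\'e des $C^*$-alg\`ebres de feuilletages}, Ann. Inst. Fourier 33 (1983).

\bibitem{HW17} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, Adv. Math. 304 (2017).

\bibitem{HW21} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to topological flows and orientable line foliations}, Adv. Math. 386 (2021).

\bibitem{HW23} I. Hirshberg and J. Wu, \emph{Long thin covers and nuclear dimension}, arXiv:2308.12504.

\bibitem{aHW} A. an Huef and D. P. Williams, \emph{Nuclear dimension of groupoid $C^*$-algebras with large abelian isotropy, with applications to $C^*$-algebras of directed graphs and twists}, arXiv:2412.10241.

\bibitem{LMW} C. Liu, X. Ma and J. Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

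\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).

\bibitem{OPR} E. Ortega, F. Perera and M. R\o rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a $C^*$-algebra}, Int. Math. Res. Not. (2012).

\bibitem{Ren} J. Renault, \emph{Topological amenability is a Borel property}, Math. Scand. 117 (2015).

\bibitem{SW} A. Sims and D. P. Williams, \emph{Amenability for Fell bundles over groupoids}, Illinois J. Math. 57 (2013).

\bibitem{Sza} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions}, Proc. Lond. Math. Soc. 110 (2015).

\bibitem{Tak} T. Takeishi, \emph{On nuclearity of $C^*$-algebras of Fell bundles over \'etale groupoids}, arXiv:1301.6883.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

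\bibitem{Voi} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

\bibitem{Weh} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\bibitem{Win} W. Winter, \emph{Decomposition rank of subhomogeneous $C^*$-algebras}, Proc. London Math. Soc. 89 (2004).

\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
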